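\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Merge}{\textsf{Merge}}
\newcommand{\Order}{\textsf{Order}}
\newcommand{\Sort}{\textsf{Sort}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}
\title{Sorting networks of constant period and logarithmic depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A comparator network has period $d$ if it is obtained by repeating one block of $d$ layers. We prove that networks of constant period can sort $n$ inputs in depth $O(\log n)$. This is optimal, and improves the bound $O(\log^2 n)$ obtained by Kuty\l owski, Lory\'s, Oesterdiekhoff and Wanka in 1994.

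The data circulate through many copies of an ordinary sorting network. The travel times are chosen so that a bounded number of trips balances the copies to polynomial accuracy. The circulation itself is produced by comparators, with large and small entries serving as carriers for the others.
\end{abstract}
\maketitle

\section{Introduction}

Two classical sorting networks have opposite virtues. Odd--even transposition sort repeats the same two layers of comparators, so it needs only $O(n)$ comparators and no control, but it takes $n$ steps~\cite{Knuth}. The network of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} takes the optimal $O(\log n)$ steps, but its layers change with time. Call a network \emph{of period $d$} if it repeats one block of $d$ layers. It is natural to ask whether constant period and logarithmic depth can be had together.

Dowd, Perl, Rudolph and Saks~\cite{DPRS} sort with period $\log n$ in depth $\log^2n$. For constant period, Schwiegelshohn~\cite{Schw} obtained depth $O(\sqrt n\log n)$, and Kik, Kuty\l owski and Stachowiak~\cite{KKS} obtained depth $O(k^2n^{1/k})$ with period $O(k)$. The periodification scheme of Kuty\l owski, Lory\'s, Oesterdiekhoff and Wanka~\cite{KLOW} turns any sorting network into one of period $5$, at the price of a factor $O(\log n)$ in depth. Applied to~\cite{AKS} it gives depth $O(\log^2n)$, which to our knowledge has remained the best bound. Logarithmic depth with constant period is known for the easier tasks of merging~\cite{KLO,Pio} and of correcting a few entries~\cite{Kik}.

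We show that the second logarithm is unnecessary.

\begin{theorem}\label{main}
There are absolute constants $d$ and $d'$ such that, for every $n\ge2$, some network of $d$ layers of standard comparators on $n$ registers sorts every input when repeated $\lceil d'\log n\rceil$ times.
\end{theorem}

Every sorting network has depth at least $\log n$, so the order of magnitude is optimal. Our constants are very large.

The difficulty is that a periodic network does not know the time. As in~\cite{KLOW}, one can lay out a sorting network of depth $T$ along a pipeline and let batches of data advance by one layer per round. But then $T$ batches are in transit, each is sorted separately, and they still have to be balanced against one another. Gaining a constant factor per trip leads to depth $\log^2n$. We use many pipelines of slightly different lengths and gain a factor $n^{\Omega(1)}$ in a bounded number of trips. This leaves an unsorted window of polynomial size, so the construction is repeated at a sequence of smaller scales, all within one block of bounded depth.

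The paper is organized as follows. Section~\ref{s.prelim} fixes notation and explains how comparators can move data. Section~\ref{s.time} proves the combinatorial result behind the balancing (Theorem~\ref{timetable}). In Section~\ref{s.main} we deduce Theorem~\ref{main} from a statement about single scales (Proposition~\ref{levels}). The network is built in Section~\ref{s.build} and analyzed in Section~\ref{s.conv}.

\section{Comparator networks, tokens, and routing}\label{s.prelim}

Logarithms are to base $2$, and all implied constants are absolute.

\subsection{Configurations}

By the zero--one principle~\cite[\S5.3.4]{Knuth} it suffices to sort zeros and ones. We use one register for each integer. A \emph{configuration} is the set $\xi\subseteq\ZZ$ of registers holding a $1$; it is bounded below and contains all large integers. The sorted configurations are the half-lines $H(a)=\{k\in\ZZ: k\ge-a\}$, and we put $H(-\infty)=\emptyset$ and $H(\infty)=\ZZ$. The \emph{weight} of $\xi$ is
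\[
 \wt\xi=|\xi\setminus H(0)|-|H(0)\setminus\xi|.
\]
Its \emph{width} is the least size of an interval with only zeros below it and only ones above it.

The comparator $[p\to p']$ puts the larger bit in $p'$ and the smaller in $p$. It \emph{fires} if it moves a $1$. It is \emph{standard}, of \emph{length} $p'-p$, if $p<p'$. A \emph{layer} is a set of disjoint comparators, and one application of a network is a \emph{round}. A network, set or permutation is \emph{$D$-invariant} if it is invariant under translation by $D$.

We use the following facts without comment. Networks preserve inclusions $\xi\subseteq\zeta$ and do not increase $|\xi\triangle\zeta|$. Standard networks do not increase the width. A standard comparator whose length is at least the width does not fire.

\subsection{Sorters and halvers}

We need two results of~\cite{AKS}. First, $B$ registers can be sorted by a standard network of depth $O(\log B)$. Second, on $2\lambda$ registers there is a standard network of depth $O(1)$, a \emph{halver}, with the following property. If the input has $s\le\lambda$ ones, at most $s/4$ of them end in the lower half; if it has $s\le\lambda$ zeros, at most $s/4$ of them end in the upper half.

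The next lemma is Pratt's Shellsort~\cite{Pratt} with large increments, as proposed by Chazelle (see~\cite{Sedg}).

\begin{lemma}\label{shell}
Let $B\ge64$ be a power of two, $r\ge1$ and $w\le B^r$. Some standard $B$-invariant network sorts all configurations of width at most $w$. It consists of $O(r^2)$ \emph{passes} of depth $O(\log B)$, and the lengths in each pass lie in $\{h,2h,\dots,Bh\}$ for some $h\le w$.
\end{lemma}

\begin{proof}
Let $a$ be the largest odd number with $a(a+2)\le B/2$, and let $b=a+2$. For each $h=a^ib^j\le w$, in decreasing order, we sort every residue class modulo $h$. This operation is monotone and commutes with translations, so it preserves every relation $\xi+h'\subseteq\xi$. Hence these relations hold for $h'=ah$ and $h'=bh$ when we reach $h$. Every integer at least $ab$ is a nonnegative combination of $a$ and $b$, so each class then has width at most $B/2$.

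Since $h$ is odd, cutting a class before its elements divisible by $B$ gives pieces of size $B$. Sort these pieces, and then sort those obtained by cutting before the elements congruent to $B/2$. This sorts the class.
\end{proof}

\subsection{Tokens and routing}

Place on each register a \emph{token} that carries its bit. A comparator $[p\to p']$ can be read in two ways. Read \emph{directly}, it leaves the tokens in place. Read as an \emph{exchange}, it makes them trade places, and the token that started at $p$ receives the larger bit. Either way we obtain a comparator between two tokens, and the motion of the tokens does not depend on the input. A reading does not alter the network.

Let $C=2\kappa+8$, with $\kappa$ from Theorem~\ref{timetable}, and let $K=2^C$. Each token belongs to a \emph{track} $x\in\{0,1\}^C$. Tracks are ordered coordinatewise, with maximum $\top$ and minimum $\bot$, and $|x|=\sum x_i$. A comparator from a token of track $x\ne\top$ to a token of track $\top$ is a \emph{leak}. Leaks from $\bot$ are \emph{outer}. All other comparators between tokens are \emph{inner}.

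If the $\top$ tokens hold large entries and the $\bot$ tokens small ones, leaks do not fire, and exchanges simply transport the data. Transport by opposite streams of ones and zeros is the basis of~\cite{KLOW}. A maximal letter is used to make one-way sorting operators rotate the other letters in~\cite[Proposition~4.1]{HST}. We need a bounded-depth form of these devices.

A \emph{wire} is a residue class modulo $D$. Let $Y$ be a union of wires, partitioned into \emph{groups} of $K$ wires, with one wire of tokens of each track in every group. Tokens keep their group as they move.

\begin{lemma}\label{route}
Let $D\le\mu\le\Lambda$ with $D\mid\Lambda$. Let $\pi$ be a product of at most four $D$-invariant involutions of $Y$, each moving points by at most $\mu$. There is a standard network on $Y$ of depth $O(1)$ which, read entirely as exchanges, has the following properties.
\begin{itemize}
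\item All comparators are leaks, and the inner ones join tokens of one group.
\item The token at $p$ ends at $\pi(p)+(K-1)d$ if its track is $\top$, and at $\pi(p)-d$ otherwise. The \emph{drift} $d=O(\Lambda)$ is a multiple of $\Lambda$ independent of $p$.
\item Each length is at least $\Lambda$, is $O(\Lambda)$, and is within $O(\mu)$ of a multiple of $\Lambda$.
\end{itemize}
A $D$-invariant permutation has such a factorization, with $\mu=O(D^2)$, if its displacements over one period have sum $0$ and absolute sum $O(D^2)$.
\end{lemma}

\begin{proof}
An involution swaps some pairs of wires and fixes the others pointwise. The swapped pairs form a multigraph of degree at most $K$ on the groups. After coloring its edges with $2K$ colors, we may assume that each group takes part in at most one swap. We treat each swapping pair of groups, and each remaining group, separately.

On these $2K$ or $K$ wires of tokens, join each $\top$ wire to the other wires of its group and to every $\bot$ wire. This graph is connected. Two adjacent wires can be exchanged by one layer with a length in $[\Lambda,\Lambda+D)$, which moves the $\top$ tokens up. So $O(1)$ layers put all tokens on the right wires. The displacements still needed to realize $\pi$ form a vector $e$ of sum $0$. Its entries are multiples of $D$, are $O(\Lambda)$, and are within $O(\mu)$ of multiples of $\Lambda$.

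Exchanging two adjacent wires twice raises the $\top$ tokens by $h$ and lowers the others by $h$, for any multiple $h\ge3\Lambda$ of $D$. The vector with entries $2(K-1)$ at $\top$ and $-2$ elsewhere is a combination of all these edge moves with coefficients $1$ or $2$. The vector $e$ is a combination of the moves along a spanning tree. For $d$ a large constant multiple of $\Lambda$, all coefficients of the total displacement required are therefore at least $3\Lambda$, and it can be realized.

For the last assertion write $\pi=\pi_1\pi_2$, where $\pi_2$ preserves each interval $[iD,(i+1)D)$ and $\pi_1$ permutes the wires in a single cycle. The displacements of $\pi_1$ sum to $0$, so its orbits meet each wire once and have diameter $O(D^2)$. Finally, every finite cycle is a product of two involutions.
\end{proof}

\section{Mixing timetables}\label{s.time}

A \emph{timetable of mean $T$} consists of a finite set of \emph{pipelines} $Z$, a doubly stochastic matrix $\Pi$ indexed by them, and integer lengths $\ell(Z)$ of average exactly $T$ with $|\ell(Z)-T|\le T/16$. A \emph{batch} is a pair $(Z,t)$ with $t\in\ZZ$; it is alive during $(t-\ell(Z),t]$. Its random \emph{parent} is $(Z',t-\ell(Z))$ with probability $\Pi(Z,Z')$. Iterating, a batch has a random \emph{ancestor} alive at any earlier time.

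\begin{theorem}\label{timetable}
There are absolute integers $\kappa$ and $c_0$ with the following property. Let $T\ge64$ be a power of two, let $0<\eps\le1/2$, and let $N,B$ be integers with $\log N\ge c_0(\log(1/\eps)+\log^2T)$ and $B\ge N^2$. Then there is a timetable of mean $T$, with $N$ pipelines and entries in $\frac1B\ZZ$, such that for every $t_0$ the ancestors at time $t_0$ of any two batches ending at or after $t_0+\kappa T$ have laws within $\eps$ in total variation.
\end{theorem}

It is essential that $\kappa$ does not depend on $\eps$. We start from a coloring that forgets its past in three steps. Finitely dependent proper colorings of $\ZZ$ were discovered by Holroyd and Liggett~\cite{HL}. By a result of Schramm proved there, none is a function of a finite Markov chain, so an error term is unavoidable in the next lemma.

\begin{lemma}\label{color}
For every $r\ge1$ there is a Markov chain with $512\cdot256^r$ states, colored with $512$ colors, in which consecutive states have different colors and the laws after three steps from any two states are within $2^{-r}$.
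\end{lemma}

\begin{proof}
Let $|\Sigma|=256$. A state is $y=(e,s,\omega)\in\Sigma\times\{\pm1\}\times\Sigma^r$, and its color is $(e,s)$. We identify operators with their kernels for the uniform probability measure. Let $k(a,a')$ be $1$ if $a=a'$ and $-1/255$ otherwise, and put
\[
 k_n(y,y')=[\omega_i=\omega'_i\text{ for all }i<n]\,k(\omega_n,\omega'_n)\qquad(1\le n\le r).
\]
Then $k_n$ is a multiple of the orthogonal projection onto the functions of $\omega_1,\dots,\omega_n$ that have mean zero in $\omega_n$. Let $\Omega$ be the fourth tensor power of the $4\times4$ matrix with $-\frac12$ on the diagonal and $\frac12$ elsewhere. It is symmetric and orthogonal, with entries $\pm\frac1{16}$ and row sums $1$. The formula
\[
 Uf(y)=s\sum_a\Omega(e,a)f(a,\omega_1,\dots,\omega_{r-1})
\]
defines an isometry from the functions of $\omega$ into the functions odd in $s$. Extend it by zero on the orthogonal complement, and set
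\[
 V_0=\sum_{n=1}^r\bigl(I+(-1)^nU\bigr)k_n\bigl(I-(-1)^nU^*\bigr).
\]
We have $k_nU=U^*k_n=0$, $U^*Uk_n=k_n$, and $k_nk_{n'}=0$ for $n\ne n'$. Hence $V_0^2=0$.

Let $X=\sum_n(-1)^n(Uk_n-k_nU^*)$. The kernel of $Uk_1$ is at most $1/15$ in absolute value. For $n\ge2$, the kernels of $Uk_n$ at a given point are a common factor $\pm\frac1{16}$ times an initial part of a sequence $1,\dots,1,-\frac1{255},0,\dots$. The alternating signs thus give $|X|\le2(\frac1{15}+\frac{16}{255})<0.26$.

Fix $\psi:\Sigma\to\{\pm1\}$ of mean zero, and put
\[
 V_1(y,y')=-\psi(e)\psi(e')X\bigl(y,(e,s,\omega')\bigr),\qquad V=V_0+V_1.
\]
The range of $V_1$ consists of odd functions, and $V_1$ kills both odd functions and functions of $\omega$. So $V_1V=0$ and $V^3=V_0V_1V=0$. Also $V$ kills constants and its range has mean zero. Writing $\mathbf 1$ for the constant kernel, we get $(\mathbf 1+V)^3=\mathbf 1$.

The transition kernel is $\Theta=\mathbf 1+V-k_r$. Expanding $V_0$ gives
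\[
 \Theta=1-ss'k(e,e')+\bigl(1-ss'[e=e']\bigr)\sum_{n<r}k_n+X+V_1 .
\]
This vanishes when the colors agree. Otherwise it is at least $1-\frac2{255}-0.52>0$. Its rows have mean $1$. Since $k_r$ has norm $2\cdot256^{-r}$ on $\ell^\infty$, the norm of $\Theta^3-\mathbf 1$ is at most $7\cdot256^{-r}\le2^{-r}$.
\end{proof}

An \emph{$s$-clock} is a finite Markov chain with marked states such that, on every trajectory, the gaps between visits to marked states lie in $[s,2s]$. These visits are its \emph{ticks}.

\begin{lemma}\label{clock}
For $T\ge2$ a power of two and $0<\eta\le1/2$, there is a $T$-clock with $2^{O(\log(1/\eta)+\log^2T)}$ states such that two copies, started anywhere, can be coupled to agree from time $O(T)$ on with probability $1-\eta$.
\end{lemma}

\begin{proof}
A single marked state is a $1$-clock. Put $\mu=\log(\eta^{-1}\log T)$, and suppose that an $s$-clock is given with $s=T/2^i$, $i\ge1$. Color its ticks by letting the chain of Lemma~\ref{color}, with $r=\lceil\mu2^{-i/2}\rceil$, take one step at each tick. Order the colors and select the ticks whose color exceeds those of both neighbors. Consecutive selected ticks $t<t'$ satisfy $2s\le t'-t=O(s)$. Put new ticks at $t+2sk$ for $0\le k<\lfloor(t'-t)/2s\rfloor$. Their gaps lie in $[2s,4s]$.

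After a fixed delay $O(s)$, the new ticks are determined by the ages and colors of the last $O(1)$ old ticks. Add this record and the state of the color chain to the state, and keep only the states that occur on two-sided trajectories. The result is a $2s$-clock, and the number of states has been multiplied by $2^{O(r+\log T)}$.

Once the old clocks agree, the color chains can be coupled within $3\lceil2^{i/2}\rceil$ ticks, except with probability $2^{-\mu}$. The records agree $O(1)$ ticks later. This takes time $O(T2^{-i/2})$. Summing over $1\le i\le\log T$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{timetable}]
Let $\eta$ be a small constant multiple of $\eps/T^2$, and take a $32T$-clock from Lemma~\ref{clock}. Cut each gap $g$ into $\lfloor g/T\rfloor$ or $\lceil g/T\rceil$ pieces, as equal as possible, choosing their number at random with mean $g/T$. The pieces have lengths within $T/32+1$ of $T$, and stationary mean length $T$. Label each piece by its position in its gap, the length of the gap, the number of pieces, and the two bounding states. The labels form a Markov chain $\Pi_1$ on a set $\mathcal Y$ of size $2^{O(\log(1/\eps)+\log^2T)}$.

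Read the time of the clock backwards, so that the next piece is the parent. Any two ancestral lines can be coupled to coincide after time $O(T)$ with probability $1-\eta$. This fixes $\kappa$. By the Markov property we may start the coupling near time $t_0+\kappa T$, so only $O(1)$ transitions matter. Changing every row by $\eta'$ therefore adds only $O(\eta')$ to the failure probability.

Replace $\Pi_1$ by $\Pi_2=(1-\eta)\Pi_1+\eta/|\mathcal Y|$. Its stationary law $\nu$ satisfies $\nu\ge\eta/|\mathcal Y|$, so $N\nu\ge1/\eta$ if $c_0$ is large. In the stationary regime, the probability that a piece ends at a given time is the inverse of the mean length. By coupling with $\Pi_1$, it is $1/T+O(\eta)$. So the mean length under $\nu$ is $T+O(\eta T^2)$.

Take $n_y$ pipelines with label $y$, where $|n_y-N\nu(y)|<1$ and $\sum n_y=N$. Give a pair of pipelines with labels $y,y'$ the entry $(1-\eta)\Pi_2(y,y')/(N\nu(y'))$. All row and column sums lie in $[1-2\eta,1]$. Round the entries down to multiples of $1/B$, and greedily add such multiples until the matrix is doubly stochastic. Each row is within $O(\eta)$ of a step of $\Pi_1$ followed by a uniform choice of a pipeline with the new label. Finally, make the average length exactly $T$ by changing by $1$ the lengths of at most a fraction $O(\eta T^2)$ of the pipelines with each label. The total error is $O(\eta T^2)\le\eps$.
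\end{proof}

\section{Sorting by successive reductions of the width}\label{s.main}

Let $\rho$ be a large absolute constant and let $L$ be sufficiently large, both powers of two. Put $L_j=L/\rho^j$ and $W_j=2^{L_j}$, and let $J$ be the largest index with $L_{J+1}\ge\log L$. Thus $J\le\log L$ and $L\le W_{J+1}\le W_J\le L^{O(1)}$. Put $A_j=j^2$ for $j<J$, and $A_J=\log^3L$. The next two sections prove the following.

\begin{proposition}\label{levels}
There is a standard network on $\ZZ$ of depth $O(1)$ such that
\begin{itemize}
\item[(a)] for $1\le j\le J$, it takes width at most $W_{j-1}$ to width $O(A_jW_j)$ in $O(j^2L_j)$ rounds;
\item[(b)] it sorts every configuration of width at most $W_J$ in $O(L^{1/2})$ rounds.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $L=O(\log n)$ with $W_0\ge n$. Lemma~\ref{amplify} below bridges the gaps between the ranges in Proposition~\ref{levels}. With (a) for $j+1$, it takes width $O(A_jW_j)$ to $W_j$ in $O(j^8L_j)$ rounds when $j<J$. With (b), it does so for $j=J$ in $O(L^{1/2}\log^9L)$ rounds. Since $\sum_jj^8\rho^{-j}$ converges, width $n$ is sorted in $O(L)$ rounds. Now put zeros below register $1$ and ones above register $n$. Comparators with an end outside $[1,n]$ never fire, and we delete them.
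\end{proof}

\begin{lemma}\label{amplify}
Let $A\ge1$, $\eta=1/(200A)$ and $4\mid W$. If a standard network takes width at most $W$ to width at most $\eta W$ in $t$ rounds, then it takes width at most $AW$ to width at most $W$ in $O(A^3t)$ rounds.
\end{lemma}

\begin{proof}
Cut $\ZZ$ into consecutive intervals $I_i$ of size $W/4$, and time into epochs of $t$ rounds. In total, ones cross the cuts $O(A^2W)$ times. So one of the first $O(A^3)$ epochs has at most $\eta W$ crossings. During this epoch $I_i\cup I_{i+1}$ evolves, up to $\eta W$ registers, as it would with zeros below it and ones above it. Afterwards, $I_i$ has at most $2\eta W$ ones or $I_{i+1}$ has at most $2\eta W$ zeros, for every $i$. Let $[p,p+W/4)$ be the lowest interval with more than $2\eta W$ ones. Then at most $W/10$ ones lie below it and at most $W/10$ zeros lie above it, and this remains true.

Suppose that the lowest $1$ is at $a<p$, and put $a'=\min(a+W,p)$. The configuration $\xi\cup[a',\infty)$ has width at most $W$. Comparing with it, we see that after one more epoch no $1$ lies below $a'-W/5$. After $O(A)$ epochs no $1$ lies below $p-W/5$. The same argument applies to the zeros.
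\end{proof}

The smallest scales are handled by halvers of a bounded number of sizes, in the spirit of~\cite{KKS}.

\begin{lemma}\label{small}
There is a standard $W_J$-invariant network $\cH$ of depth $O(1)$ that sorts width at most $W_J$ in $O(L^{1/2})$ rounds, even if arbitrary standard networks are inserted between the rounds.
\end{lemma}

\begin{proof}
Take $O(1)$ powers of two $\lambda$, from $W_J/2$ down to $1$, with consecutive ratios at most $L^{1/4}$. For each of them apply halvers to the intervals $[(i-1)\lambda,(i+1)\lambda)$, first for even and then for odd $i$. Fix $\lambda$, and let $\lambda F(i)$ be the number of ones below $i\lambda$. This number never increases, and after one round the new $F(i)$ is at most
\begin{equation}\label{halve}
 \max\bigl\{\tfrac34F(i-1)+\tfrac14F(i+1),\ \tfrac14F(i-1)+\tfrac34F(i+1)-\tfrac12\bigr\}.
\end{equation}
Let $[z\lambda,\infty)$ be the sorted configuration, and put
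\[
 g_\tau(x)=10\ln\bigl(1+e^{((x-z)/2+\tau)/10}+e^{(x-z)/10}\bigr),\qquad \nu=\min(g_\tau',1-g_\tau').
\]
Here $g_\tau'$ and $10g_\tau''$ are the mean and variance of a variable with values $0,\frac12,1$. Thus $g_\tau''\le\nu/10$, and $\nu$ changes by a factor at most $e^{1/10}$ over unit distance. Also $\partial_\tau g_\tau\le2\nu$, and $g_\tau$ is convex in $\tau$. For $F=g_\tau$, the expression~\eqref{halve} is therefore at most $g_\tau+0.06\nu-0.45\nu\le g_{\tau-1/8}$.

If the width is at most $X\lambda$, then $F\le g_{2X}$. After $O(X)$ rounds $F\le g_0$, which forces width $O(\lambda\log2\lambda)$. Each scale thus takes $O(L^{1/4}\log L)$ rounds. At the end the width is $O(1)$, and every further round removes an inversion until none is left.
\end{proof}

\section{Construction of the network}\label{s.build}

The constants $c_1,c_2,\rho,m,c$ are powers of two, each large in terms of the preceding ones. The network has a \emph{level} $j$ for each $1\le j\le J$, responsible for case $j$ of Proposition~\ref{levels}(a).

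\subsection{The ring}

Let $\phi_j$ be the power of two in $(1/(16j^2),1/(8j^2)]$, so that $\sum\phi_j<1/4$. Put $T_j=cmL_j/\phi_{j+1}$ and $S=T_1$, and let $P$ be the power of two in $(J,2J]$. The register $K(Sa+s)+x$, with $0\le s<S$ and $0\le x<K$, has \emph{height} $a$, \emph{floor} $s$ and \emph{slot} $x$. We identify slots with tracks.

The floors form a ring $\ZZ/S$. Its first quarter begins with consecutive arcs $\cA_1,\dots,\cA_{J+1}$, and its second quarter with consecutive arcs $\cF_1,\dots,\cF_J$, where $\cA_j$ and $\cF_j$ have $\phi_jS$ floors. The second half of the ring is $\cF_0$. Divide each $\cA_j$ into $m$ equal parts.

The \emph{zones} of level $j$ are the $O(1)$ arcs obtained by cutting the ring at $0$, $S/4$, $S/2$, at the ends of $\cF_j$, and at the ends of the parts of $\cA_j$ and $\cA_{j+1}$. The parts of $\cA_j$ are its \emph{working zones}. Divide each zone into $S/T_j$ equal pieces and shift these forward by $j$ floors. The results are the \emph{segments} of the zone. Their lengths are multiples of $cL_j$, hence of $P$. One segment from each zone makes $T_j$ floors in total.

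A round has four parts, in this order: the program layers, the conveyor, the main switches, and the fine switches.

The \emph{conveyor} uses Lemma~\ref{route} with $D=\mu=\Lambda=W_J$. A group consists of the $K$ slots at one floor and height, with their translates by multiples of $W_J$. Split each layer of $\cH$ according to the slots of the two ends of its comparators. For each resulting layer, route within groups so that its comparators lead from $\bot$ tokens to $\top$ tokens, apply it, and route back. Finally, route each floor to the next one, keeping heights and slots.

\subsection{The program of a level}

Fix $j$ and put
\begin{gather*}
 T=T_j,\qquad \eps=1/W_{j+1},\qquad R=W_{j+1}^{c_1},\qquad B=W_{j+1}^{c_2},\\
 Q=B^2,\qquad G=KSR,\qquad D=GQ,\qquad w=4W_{j-1}/G .
\end{gather*}
We add a subscript when another level is meant. Note that $S=O(W_{j+1})$, $T=O(\log^3W_{j+1})$ and $D^3\le W_j$. Let $\Delta$ be a multiple of $Q$ of order $A_jW_j/G$, with a large constant fixed below.

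The program acts on tokens $(x,k)$, where $x$ is a track and $k\in\ZZ$ is the \emph{index}. We write $\xi_x$ for the configuration on track $x$. The intervals $[bB,(b+1)B)$ are \emph{blocks}, and $b\bmod B$ is the \emph{class} of the block and of its indices. There are three procedures.
\begin{itemize}
\item \Merge. For $d=w,w/2,\dots,Q$, perform in one round a \emph{fold}: all comparators $(1y,k)\to(0y,k+\Delta+d)$, followed by all comparators $(0y,k)\to(1y,k+\Delta)$, where $y\in\{0,1\}^{C-1}$.
\item \Order. In one round, for each coordinate in turn, apply all comparators $(x,k)\to(x',k+\Delta)$, where $x'$ is $x$ with that coordinate raised.
\item \Sort. On each track, sort every residue class modulo $B$ by Lemma~\ref{shell}, for width $w/B+2$. Then rotate block $b$ cyclically by $b$ places, for every $b$. Then sort the residue classes again.
\end{itemize}
The rotation is the balancing device of~\cite{Leighton,SS}. The \emph{program} is
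\[
 \Merge,\ \Order,\ \Sort,\ \Order,\ \Sort.
\]
Since $\log w=O(\log B)$, it splits into $m$ \emph{steps} of $O(\log B)$ rounds, where a step is a pass, an \Order, at most $\log B$ consecutive folds, or empty. The rotations take place between steps.

\subsection{Pipelines and switches}

We build the levels in the order $j=J,\dots,1$. The \emph{background} of level $j$ consists of the conveyor, the levels $i>j$, and the \Sort{} comparators of the levels $i<j$. In it we read all routing networks and folds as exchanges, and everything else directly. The tokens of this reading are called \emph{seats}; the track of a seat is its slot at the start of a round. Levels $i<j$ do not move the seats, so their motion is known when level $j$ is built. The next lemma is proved after the construction, by induction on the levels.

\begin{lemma}\label{background}
Each seat advances one floor per round and keeps its slot. Consider the seats that enter a segment of level $j$ at the same time, until they leave it.
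\begin{itemize}
\item[(a)] Each is displaced by $O(A_jW_j)$, and all exchanges have length $O(W_j)$. In the zones of the first quarter, each round moves the seats of one track by a common translation.
\item[(b)] Every inner comparator at one of these seats joins it to another of them. It is a leak, except that in the arcs $\cA_i$, $i\ne j$, it may also lead from a track to a larger track, or upward within a track.
\item[(c)] The entry heights of two seats so joined differ by $uh+v$ modulo $RQ$, with $|u|,|v|\le W_{j+1}^2$. The integer $h$ depends only on the zone, and is $0$ outside $\cA_{j+1}$.
\end{itemize}
\end{lemma}

For each zone we partition $\ZZ/RQ$ into $R$ parts of size $Q$. Classifying the seats by entry height then splits each segment into $R$ \emph{strands}. In each track of a strand, number the seats increasingly, so that seat $k$ has an entry height $a$ with $\lfloor k/Q\rfloor=\lfloor a/RQ\rfloor$. An inner comparator of the background is \emph{rare} if it joins different strands, or different classes in a working zone. We choose the partitions so that
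\begin{equation}\label{rare}
 \text{at most a fraction $\eps/(TG)$ of the heights modulo $RQ$ meet rare comparators.}
\end{equation}

Outside $\cA_{j+1}$, put $a$ in part $\lfloor a/B\rfloor\bmod R$. By (c) the fraction is then at most $2W_{j+1}^2/B$. For a zone in $\cA_{j+1}$, write $M=RQ$ and use Dirichlet's theorem to choose $1\le t\le\sqrt M$ with $th/M$ within $1/\sqrt M$ of an integer. Order the residues $a$ by the fractional part of $ta/M$, and cut the list into $R$ equal parts. These fractional parts are equally spaced, with equal multiplicities and spacing at most $1/\sqrt M$. Adding $uh+v$ to $a$ moves them on the circle by at most $2W_{j+1}^2/\sqrt M$. So the fraction is $O(RW_{j+1}^2/\sqrt M)$. In both cases~\eqref{rare} holds for large $c_2$.

Each zone has $N=RS/T$ strands, which we number segment by segment. Take a timetable from Theorem~\ref{timetable} for $T,\eps,N,B$. Order its pipelines greedily so that the sums $\sigma_i=\sum_{k<i}(\ell(Z_k)-T)$ satisfy $|\sigma_i|\le T/16$. Write $\sigma_i=\sigma_i'+\sigma_i''$ with $P\mid\sigma_i'$ and $0\le\sigma_i''<P$. Mark strand $i$ of $\cF_0$ at $\sigma_i'$ floors before its midpoint, and strand $i$ of $\cF_j$ at $\sigma_i''$ floors before its midpoint.

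The pipeline $Z_i$ runs through strand $i$ of every zone, in a fixed order that begins with the working zones. On reaching a mark, however, it jumps to the mark of strand $i+1$, taken modulo $N$. Its length is thus $T+\sigma_{i+1}-\sigma_i=\ell(Z_i)$. The tokens of level $j$ ride on the seats, and those that enter a pipeline together form a batch.

The tokens change seats by two $D$-invariant permutations. The \emph{fine} permutation performs the jumps in $\cF_j$. The \emph{main} permutation performs the jumps in $\cF_0$ and all moves from ends to beginnings of strands. We choose them with displacements $O(D)$, subject to the following rules.
\begin{itemize}
\item In the working zones, token $(x,k)$ has seat number $k+Qs$ in track $x$, where $s$ depends only on the track and the segment. This is possible by Lemma~\ref{background}(a). The rotations of \Sort{} are included in the main permutation.
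\item At the start of $Z$, exactly $B\,\Pi(Z,Z')$ classes are filled from the end of $Z'$. Track $(x_1,\dots,x_C)$ is filled from track $(x_2,\dots,x_C,x_1)$. All other moves preserve tracks.
\item At the start of a pipeline, and at every change of seats after the working zones, tokens are \emph{renumbered} by their seats.
\end{itemize}
In each permutation we shift one renumbered wire by a further $O(D^2)$, to make the total displacement zero.

The \emph{switch} for such a permutation $\pi$ has two halves. The first realizes $\pi$ by Lemma~\ref{route} with $\Lambda=W_j$. Its groups are the tokens of one batch with congruent indices modulo $Q$. The second half realizes $\pi^{-1}$, with the same groups and with $\Lambda=W_{j-1}$. It is inactive at widths up to $W_{j-1}$, and it cancels the first half in the background of the levels $i<j$.

Token $(x,k)$ always lies within $O(A_jW_j)$ of register $Gk$. We choose $\Delta$ so that this distance, and the lengths of the exchanges in the background and in the first halves, are at most $G\Delta/4$.

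Finally, we install each step of the program in its working zone, on consecutive floors of every segment, avoiding the first and last $P$ floors. The \Sort{} comparators are standard, with lengths divisible by $GB$. Those of \Merge{} and \Order{} are standard, with lengths at least $G\Delta/2\ge W_j$.

\begin{proof}[Proof of Lemma~\ref{background}]
The two halves of a switch together produce only a drift. A fold, read as two exchanges, translates two tracks and returns them to their slots, and its comparators lead from $0y$ to $1y$. The comparators of $\cH$ are outer leaks. Every group lies within one floor. In the first quarter, switches and folds act alike on all strands of a floor. This gives (b) and the assertions on slots and translations. The margins of $P$ floors keep each step inside the segments of the zone that contains it.

Let $j<J$. A seat meets $O(T_j/L_{j+1})=O(j^2)$ segments of level $j+1$. In each of them, the second halves of switches and the folds of level $j+1$ have total length $O(W_j)$. All other exchanges have length $O(W_{j+1})$. If $j=J$, only the conveyor moves seats, by $O(W_J)$ in each of at most $T_J=O(\log^3L)$ rounds. This proves (a).

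For (c) we compute modulo $D$, which divides $W_j$ and corresponds to the height $RQ$. The second halves of level $j+1$ contribute $O(W_{j+1})$ per round. So do the other routing networks if $j<J$, while for $j=J$ the groups and drifts of the conveyor contribute nothing. Within one step of level $j+1$, each length is at most $B_{j+1}$ times a fixed stride, up to $O(A_{j+1}W_{j+1})$; this stride defines $h$. For $i\ge j+2$, exchanges have length $O(W_{j+1})$ and program comparators have length $O(B_iW_{j+1})$. For $i<j$, the \Sort{} lengths are multiples of $B_i$, hence of $D$. Summing over at most $T$ rounds gives (c).
\end{proof}

The program layers of different levels occupy disjoint floors, and so do the fine switches. The main switch of level $j$ uses only floors congruent to $j$ modulo $P$. Hence all levels run in parallel, and a round has depth $O(1)$. At width at most $W_J$ the routing networks of the conveyor do not fire, so Lemma~\ref{small} gives Proposition~\ref{levels}(b).

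\section{Convergence at a single level}\label{s.conv}

Fix $j$ and start, at time $0$, from width at most $W$, where $W_j\le W\le W_{j-1}$. Put $E=\Delta+\eps W/G$.

\begin{theorem}\label{onelevel}
After $O(T)$ rounds the width is $O(GE)=O(A_jW_j+\eps W)$.
\end{theorem}

Since $W_{j-1}=\eps^{-\rho^2}$ and $T=O(j^2L_j)$, a bounded number of applications gives Proposition~\ref{levels}(a). We first prove the theorem with the rare comparators omitted (Proposition~\ref{ideal}), and then restore them.

The second halves of level $j$ never fire, nor does anything in the levels $i<j$ except \Sort. We discard these comparators. Besides its program and the rare comparators, a batch is then subject only to
\begin{itemize}
\item outer leaks, shared with any batch alive at the time;
\item inner leaks within the batch, which stay within a class during the program;
\item after the program, comparators within the batch that lead to a larger track or upward within a track;
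\item $O(1)$ renumberings, each changing indices by $O(\Delta)$.
\end{itemize}
By the choice of $\Delta$, every comparator from an index $k$ to an index $k'$, rare or not, has $k'\ge k-\Delta$.

To \emph{omit} a comparator means to move its tokens as before without comparing their bits. The width may then grow, but only by $O(W_j)$ per round. So all tracks considered below have width at most $w$, and their weights lie in an interval of length $O(W/G+T\Delta)$.

\subsection{Two comparison principles}

\begin{lemma}\label{sort}
Let a track enter \Sort{} with configuration $\xi$. If leaks remove no $1$ inside $H(a)$, it ends up containing $H(\wt(\xi\cap H(a))-O(Q))$. If leaks add no $1$ outside $H(a)$, it ends up contained in $H(\wt(\xi\cup H(a))+O(Q))$.
\end{lemma}

\begin{proof}
Suppose first that there are no leaks. After the first sorting, each residue class modulo $B$ is a half-line. The rotation gives each new residue class every $B$th element of each old one, so the new weights differ by $O(B)$. After the second sorting the width is $O(Q)$.

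In general, round $a$ to a multiple of $B$, down in the first case and up in the second. The leak-free evolution of $\xi\cap H(a)$ stays inside $H(a)$, and hence inside the track. Dually, that of $\xi\cup H(a)$ contains the track.
\end{proof}

\begin{lemma}\label{persist}
Omit the rare comparators. Let $a$ be a nondecreasing function on the tracks, possibly with infinite values. Suppose that, at some time after \Merge, a batch has $\xi_x\supseteq H(a(x))$ for all $x$, and that outer leaks remove no $1$ inside $H(a(\bot))$. Then $\xi_x\supseteq H(a(x)-O(\Delta))$ for the rest of its life. The dual statement holds for upper bounds, if outer leaks add no $1$ outside $H(a(\top))$. If $a$ does not depend on $x_1$, we may start before \Merge.
\end{lemma}

\begin{proof}
Round $a$ to multiples of $Q$. On either of the families
\[
 H\bigl(a(x)-\Delta(C-|x|)\bigr)\qquad\text{and}\qquad H\bigl(a(x)+\Delta|x|\bigr),
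\]
none of the comparators in question within the batch fires, and the rotations act trivially. Outer leaks preserve the inclusions by hypothesis. Each renumbering costs $O(\Delta)$.
\end{proof}

\subsection{Convergence without rare comparators}

\begin{proposition}\label{ideal}
Omit the rare comparators. There are a time $t_1=O(T)$ and a number $\theta$ such that, at time $t_1$, every track of every batch lies between $H(\theta-O(E))$ and $H(\theta+O(E))$.
\end{proposition}

\begin{proof}
Each step below concerns the batches from a sufficiently late time $O(T)$ on, so that all ancestors involved satisfy the earlier steps.

After translating track $x$ by $-\Delta|x|$, \Order{} sorts along each coordinate of the cube in turn, and each sorting preserves the earlier ones. Hence $\wt\xi_x+\Delta|x|$ is nondecreasing in $x$ after an \Order. For a batch $\beta$, let $u_\beta(x)$ be this quantity after the second \Order. Define
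\[
 \Phi u(x)=\tfrac12\bigl(u(x_2,\dots,x_C,0)+u(x_2,\dots,x_C,1)\bigr).
\]
Then $\Phi^Cu$ is constant, equal to the mean $\bar u$ of $u$.

\emph{Step 1: outputs.} At the end of its life, $\beta$ satisfies
\begin{equation}\label{out}
\begin{aligned}
 \xi_x&\supseteq H(u_\beta(x)-O(\Delta))&&\text{if }x\ne\bot,\\
 \xi_x&\subseteq H(u_\beta(x)+O(\Delta))&&\text{if }x\ne\top.
\end{aligned}
\end{equation}
Indeed, let $v$ be the weight of $\xi_\top$ after the first \Order. All tracks then have weight at most $v+O(\Delta)$. Leaks only add ones to $\top$ and only remove ones from the other tracks. By Lemmas~\ref{sort} and~\ref{persist}, from the end of the first \Sort{} on we have $\xi_\top\supseteq H(v-O(\Delta))$ and $\xi_x\subseteq H(v+O(\Delta))$ for $x\ne\top$. Inner leaks can then change only indices within $O(\Delta)$ of $-v$, and truncating a track $x\ne\top$ there loses weight $O(\Delta)$. Lemma~\ref{sort} for the second \Sort, followed by Lemma~\ref{persist}, gives~\eqref{out}.

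\emph{Step 2: from parents to children.} Let $\alpha$ be the random parent of $\beta$. We claim that
\begin{equation}\label{rec}
\begin{aligned}
 u_\beta(x)&\ge\EE\,\Phi u_\alpha(x)-O(\Delta)&&\text{if }x_2=1,\\
 u_\beta(x)&\le\EE\,\Phi u_\alpha(x)+O(\Delta)&&\text{if }x_2=0,
\end{aligned}
\end{equation}
and that throughout the life of $\beta$
\begin{equation}\label{ends}
\begin{aligned}
 \xi_\top&\supseteq H\bigl(\min\nolimits_\alpha\Phi u_\alpha(\top)-O(\Delta)\bigr),\\
 \xi_\bot&\subseteq H\bigl(\max\nolimits_\alpha\Phi u_\alpha(\bot)+O(\Delta)\bigr).
\end{aligned}
\end{equation}

Round each $u_\alpha$ down to multiples of $Q$. Put $\zeta_x=\emptyset$ if $x_2=0$. If $x_2=1$, let $\zeta_x$ agree, on every class filled from $\alpha$, with
\[
 H\bigl(u_\alpha(x_2,\dots,x_C,x_1)-\Delta(C-|x|)-e\bigr).
\]
By~\eqref{out}, a suitable multiple $e=O(\Delta)$ of $Q$ gives $\zeta_x\subseteq\xi_x$ at the start of $\beta$. Each $\zeta_x$ is a union of blocks, and
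\begin{equation}\label{sep}
 \zeta_x+Q\subseteq\zeta_x,\qquad \zeta_x-\Delta\subseteq\zeta_{x'}\quad\text{for }x<x'.
\end{equation}

Run the program on $\zeta$ without leaks. If the tracks $1y$ and $0y$ agree on a class with $H(r)$ and $H(l)$, the first layer of a fold replaces $(r,l)$ by
\[
 \bigl(\min(r,l+\Delta+d),\ \max(l,r-\Delta-d)\bigr).
\]
This preserves $r+l$ and takes $r-l\in[\Delta,\Delta+2d]$ into $[\Delta,\Delta+d]$. So $r$ stays above the mean, $l$ stays below it, and both end within $O(\Delta)$ of it. Folds and \Sort{} layers are monotone, respect blocks, and commute with translation by $Q$. Therefore~\eqref{sep} holds at all times. It follows that second layers of folds, \Order{} layers and inner leaks do not fire on $\zeta$. Outer leaks are harmless because $\zeta_\bot=\emptyset$. Hence $\zeta_x\subseteq\xi_x$ throughout the program.

After \Merge, $\zeta_x$ has weight $\EE\,\Phi u_\alpha(x)+O(\Delta)$ when $x_2=1$. With Lemma~\ref{persist}, this gives the first lines of~\eqref{rec} and~\eqref{ends}. For the second lines use the upper bounds $H(u_\alpha(x_2,\dots,x_C,x_1)+\Delta|x|+e)$ when $x_2=0$, and $\ZZ$ when $x_2=1$.

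\emph{Step 3: outer leaks are confined.} Let $M_k^+(\beta)$ and $M_k^-(\beta)$ be the means of $u_\beta$ over the tracks that begin with $k$ ones and with $k$ zeros. Monotonicity gives $M_k^-(\beta)\le\bar u_\beta\le M_k^+(\beta)$. By~\eqref{rec}, for $k\ge2$,
\[
 M_k^+(\beta)\ge\EE M_{k-1}^+(\alpha)-O(\Delta),\qquad M_k^-(\beta)\le\EE M_{k-1}^-(\alpha)+O(\Delta).
\]
Let $\beta$ end at time $t$, and put $t_0=t-(\kappa+3)T$. A batch $\gamma$ ending in $[t-3T,t]$ is at most $C-2$ generations from its ancestor at time $t_0$. By Theorem~\ref{timetable}, the expectation of $\bar u$ at this ancestor is $\theta+O(E)$, with $\theta$ independent of $\gamma$. Iterating the two inequalities back to that ancestor gives
\begin{equation}\label{calm}
\begin{aligned}
 \Phi u_\gamma(\top)&=M_{C-1}^+(\gamma)\ge\theta-O(E),\\
 \Phi u_\gamma(\bot)&=M_{C-1}^-(\gamma)\le\theta+O(E).
\end{aligned}
\end{equation}
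By~\eqref{ends}, every batch alive together with $\beta$ has $\xi_\top\supseteq H(\theta-O(E))$ and $\xi_\bot\subseteq H(\theta+O(E))$. So the outer leaks of $\beta$ change only indices within $O(E)$ of $-\theta$.

\emph{Step 4: the recursion holds for all tracks.} In the second \Sort{} of $\beta$, the track $\bot$ lies in $H(\theta+O(E))$ and loses no $1$ inside $H(\theta-O(E))$. The track $\top$ contains $H(\max(v,\theta)-O(E))$ and gains no $1$ outside $H(\max(v,\theta)+O(E))$. Moreover $u_\beta(\bot)\le\theta+O(E)$ and $u_\beta(\top)\ge\theta-O(E)$. Lemmas~\ref{sort} and~\ref{persist} now give~\eqref{out} for all $x$, with error $O(E)$.

Once this holds for the parents as well, repeat Step 2 with the half-line formula for every $\zeta_x$, and with $e$ a large multiple of $E$. By~\eqref{calm}, the lower bound $\zeta_\bot$ stays inside the half-line from which outer leaks remove nothing. Likewise the upper bound for $\top$ contains every index at which they add a $1$. Thus
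\begin{equation}\label{linear}
 u_\beta=\EE\,\Phi u_\alpha+O(E).
\end{equation}

\emph{Step 5: conclusion.} Fix a late time $t_0=O(T)$ and put $t_1=t_0+(2C+3)T$. For a batch $\beta$ ending in $[t_1-3T,t_1]$, iterate~\eqref{linear} back to the ancestor at time $t_0$. This takes $O(1)$ generations and at least $C$, so $u_\beta$ is within $O(E)$ of the expectation of $\bar u$ at that ancestor. By Theorem~\ref{timetable}, $u_\beta=\theta+O(E)$ for a common $\theta$. The children of these batches therefore start with all tracks between $H(\theta-O(E))$ and $H(\theta+O(E))$. By~\eqref{ends} and Lemma~\ref{persist}, with $a$ constant, the batches alive at time $t_1$ still have this property.
\end{proof}

\subsection{Restoring the rare comparators}

\begin{proof}[Proof of Theorem~\ref{onelevel}]
In the true evolution, a comparator between tokens can fire only within distance $O(W_j)$ of the unsorted interval. By~\eqref{rare}, rare comparators therefore fire $O(E)$ times before $t_1$. Each firing increases by at most $2$ the distance to the evolution of Proposition~\ref{ideal}. Now run the true network on both configurations from time $t_1$ on. Their distance stays $O(E)$, and the second keeps its unsorted interval of size $O(GE)$. So from then on
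\begin{equation}\label{close}
 |\xi_x\triangle H(\theta)|=O(E)\quad\text{for every track of every batch.}
\end{equation}

It remains to remove the few entries that are far from their places. Call a track \emph{full} if it contains $H(\theta-O(E))$, and \emph{lean} if it is contained in $H(\theta+O(E))$. Each assertion below holds for all batches after a further $O(T)$ rounds, with larger constants.

Fullness of an upper set of tracks not containing $\bot$ passes from each zone to the next. For the zones of \Merge{} we require the set to be invariant under changing $x_1$. Indeed, in the first quarter rare comparators only join batches that entered the same segment together, and the proof of Lemma~\ref{persist} applies to all of them at once. Note here that an upward comparator within a track does not decrease $\lfloor k/Q\rfloor$. In the other zones all comparators are leaks, so the tracks $\top$ stay full, and then so do the tracks of the set, which leak only into them. The set may also contain $\bot$, provided that all tracks $\top$ are full at all times. The dual statements hold for leanness.

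By~\eqref{close} and Lemma~\ref{sort}, from the end of the first \Sort{} on, $\top$ is full and all other tracks are lean. Inner leaks in the second \Sort, rare or not, then change only indices within $O(E)$ of $-\theta$. So from its end on, every track except $\bot$ is full.

Consequently, new batches start with the tracks $x_2=1$ full and the tracks $x_2=0$ lean, and they keep this property. In particular, all tracks $\top$ are full and all tracks $\bot$ are lean at all times, so the outer leaks are confined near $-\theta$ as well. By Lemma~\ref{sort}, all tracks now leave the second \Sort{} full and lean. They stay so to the end of the batch and throughout the next generation. At some time $O(T)$, every track of every batch is therefore full and lean, which means that the width is $O(GE)$.
\end{proof}

With period $2$, each register is compared with at most two others, and sorting takes linear time. This leaves the following question.

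\begin{problem}
Determine the least period for which depth $O(\log n)$ is possible. Is it $3$?
\end{problem}

\end{document}
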